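# Occupation times and relaxation to equilibrium in the stationary ASEP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the asymmetric simple exclusion process on $\mathbb Z$ in its Bernoulli stationary state. We first show that the expected density at time $t$, given the initial configuration, is within order $t^{-1/3}$ of equilibrium and varies slowly on the scale $t^{2/3}$. It follows that the two-point function converges to the Prähofer–Spohn scaling function uniformly in space, with no averaging. At density $1/2$ this proves the conjectured $t^{4/3}$ law for the variance of the occupation time of a site. The rescaled occupation time converges to a functional of the stationary KPZ fixed point, which has the covariance of fractional Brownian motion of index $2/3$ but is not a Gaussian process. The order $t^{4/3}$ extends to all finite range exclusion processes with drift.

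## 1 Introduction

### 1.1 Background

A classical question about an exclusion process $\eta_t$ on $\mathbb Z$, stationary with density $\rho$, concerns the fluctuations of the occupation time

$$A_t=\int_0^t(\eta_s(0)-\rho)\,ds .$$

For symmetric jumps, Kipnis [19] showed that the variance has order $t^{3/2}$, and the scaling limit is a fractional Brownian motion of index $3/4$ [28]. For jumps with drift and $\rho\ne1/2$, the variance is linear in $t$ and the limit is Brownian [27, 28].

The case with drift and $\rho=1/2$ has remained open. Here density fluctuations travel at speed zero, and the variance is conjectured to have order $t^{4/3}$ (see [7, 8]). To our knowledge, the best bounds have been $t^{5/4}$ from below, in the sense of Laplace transforms [7], and $t^{3/2}$ from above [21]. A limit process has been identified in the weakly asymmetric regime [17], but not at fixed asymmetry.

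### 1.2 KPZ universality and single site observables

The conjecture comes from the identity

$$\operatorname{Var}A_t=2\int_0^t(t-s)\,S(0,s)\,ds,\qquad S(x,t)=\operatorname{Cov}(\eta_t(x),\eta_0(0)),\tag{1.1}$$

and from the prediction [23] that $S$ has a universal shape of width $t^{2/3}$.

Balázs and Seppäläinen [6] established the width. The shape was obtained for the totally asymmetric process by Ferrari and Spohn [16] and Baik, Ferrari and Péché [5]. For the ASEP it follows from work of Aggarwal [1] and Landon and Sosoe [20]. The height function is now known to converge to the KPZ fixed point [3, 22, 24], and periodic and half-space versions of the limit have been constructed [4, 13].

These results describe $S$ only after averaging over about $t^{2/3}$ sites. They do not determine $S(0,t)$, which is the value needed in (1.1). This paper removes the averaging.

### 1.3 The Model

Particles jump right at rate $p_+$ and left at rate $p_-\ge0$, with $p_+-p_-=1$. Set $q=p_-/p_+\in[0,1)$.

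A *height function* is a map $h:\mathbb Z\to\mathbb Z$ with slopes $\sigma(y)=h(y+1)-h(y)\in\{\pm1\}$. It encodes the configuration $\eta=(1-\sigma)/2$. Each site carries two Poisson clocks, of rates $p_+$ and $p_-$. When the first rings, a local minimum at that site is raised by $2$. When the second rings, a local maximum is lowered by $2$. Using the same clocks for several initial data gives the basic coupling, which preserves the pointwise order of slopes. The rules are invariant under the reflection $y\mapsto-y$.

We call $h$ *stationary with mean slope $v$* if its slopes are independent with mean $v\in(-1,1)$. Throughout, $\rho\in(0,1)$ is fixed and

$$u=1-2\rho,\qquad \chi=\rho(1-\rho),\qquad b_t=2\chi^{1/3}t^{2/3}.$$

The number $u$ is both the mean slope and the characteristic speed. The function $S(\cdot,t)/\chi$ is the law of a second class particle started at the origin.

### 1.4 Methods

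Our argument shares some features with the treatment of the stationary Higher Spin Six Vertex Model by Imamura, Mucciconi and Sasamoto [18]. They embed the stationary state, characterized by a Burke property, in a family of double sided product boundary conditions. They show that the height, *shifted by an independent $q$-Poisson variable*, is an observable of a model with step boundary conditions. The shift is removed at the end.

Like them, we use a Burke property and double sided data. A $q$-Poisson shift also appears here, conditionally on the initial configuration. For every initial height $h$, the shifted height at time $t$ has the law of a randomized minimum of $h+W$, where $W$ is the ASEP with step initial data. The shift cancels in an increment of the mean. The expected density at one site is then governed by the position of one second class particle relative to the minimizer of $h+W$. Double sided data locate this minimizer, and translation invariance turns the probabilities we need into spatial counts.

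Several ingredients have earlier sources. The algebraic identity behind Proposition 2.1 is a form of ASEP self-duality [26], of the $q$-Krawtchouk type found by Carinci, Franceschini and Groenevelt [10], and is related to color-position symmetry [9]. Approximate variational formulas for the ASEP are used in [3]. Lemma 3.1 is an identity of the kind introduced by Rains [25], whose six vertex version is used in [20]. Its application to minimizers follows Emrah, Janjigian and Seppäläinen [15]. Comparison with nearby stationary densities follows Cator and Pimentel [11]. The new step is to combine these tools into estimates at a single site.

### 1.5 Results

The first result gives the rate at which the stationary process forgets its initial configuration.

**Theorem 1.1.** There are $c,C,t_0>0$ such that, for $t\ge t_0$ and $1\le K\le t^{1/20}$,

$$\mathbb P\Big(\big|\mathbb E[\eta_t(0)\mid\eta_0]-\rho\big|>Kt^{-1/3}\Big)\le Ce^{-cK^3}.\tag{1.2}$$

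Moreover,

$$c\,t^{-2/3}\le\operatorname{Var}\big(\mathbb E[\eta_t(0)\mid\eta_0]\big)\le C\,t^{-2/3}.\tag{1.3}$$

Let $f_{\rm KPZ}$ be the Prähofer–Spohn probability density, recalled in Appendix A.

**Theorem 1.2.** We have

$$\lim_{t\to\infty}\ \sup_{x\in\mathbb Z}\left|\frac{b_t}{\chi}S(x,t)-f_{\rm KPZ}\Big(\frac{x-ut}{b_t}\Big)\right|=0 .$$

Let $\mathfrak h$ be the KPZ fixed point started from a two-sided Brownian motion of diffusivity $2$. Our main result is the following.

**Theorem 1.3.** Let $\rho=1/2$.

1. We have $f_{\rm KPZ}(0)>0$ and, as $t\to\infty$,
$$\operatorname{Var}A_t\sim 9\cdot2^{-10/3}f_{\rm KPZ}(0)\,t^{4/3}.$$
2. The limit
$$\mathcal A(t)=\lim_{\delta\downarrow0}\frac1\delta\int_0^t\big(\mathfrak h(s,\delta)-\mathfrak h(s,0)\big)\,ds$$
exists in $L^2$ and has a continuous version. As $T\to\infty$, the process $t\mapsto T^{-2/3}A_{Tt}$ converges in law in $C[0,\infty)$ to $2^{-5/3}\mathcal A$.
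3. The process $\mathcal A$ is centered, has stationary increments, and satisfies $\mathbb E\mathcal A(t)^2=9f_{\rm KPZ}(0)t^{4/3}$. The vector $(\mathcal A(1),\mathcal A(2))$ is not Gaussian.

**Corollary 1.4.** Consider an exclusion process on $\mathbb Z$ whose jump law has finite range and nonzero mean, and whose support generates $\mathbb Z$. At density $1/2$ there are $c,C>0$ such that $ct^{4/3}\le\operatorname{Var}A_t\le Ct^{4/3}$ for all large $t$.

To our knowledge these statements are new even for $q=0$. For jumps beyond nearest neighbors we obtain only the order of the variance, not its constant or a limit process.

### 1.6 Outline of the paper

Section 2 proves the representation of the shifted height. Section 3 derives estimates from double sided initial data. Section 4 proves (1.2) and an equicontinuity statement. Section 5 completes the proofs of the three theorems, and Section 6 treats finite range jumps. Appendix A states the results we cite, and Appendix B contains a lemma on Brownian motion.

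## 2 The $q$-Poisson shift and the step process

Here we express the expected density through the step process. In Sections 2–4 the time $t$ is large, and

$$w=\lfloor t^{2/3}\rfloor,\qquad \mu=t^{1/6}.$$

Constants $c,C$ may change from line to line. They are uniform over mean slopes in a compact subset of $(-1,1)$.

### 2.1 Wedges and second class particles

Let $W^x$ be the height at time $t$ started from the wedge $|\cdot-x|$. All $W^x$ use the same clocks, which are independent of every random initial height considered below.

The slopes of $W^x$ and $W^{x+1}$ differ at exactly one position $Q_x$, that of a second class particle. There $W^x$ has slope $+1$ and $W^{x+1}$ has slope $-1$. Thus

$$W^{x+1}(y)-W^x(y)=\begin{cases}+1,&y\le Q_x,\\-1,&y>Q_x.\end{cases}\tag{2.1}$$

Call $h$ *admissible* if it has infinitely many slopes $-1$ on the left and infinitely many slopes $+1$ on the right. All our random heights are almost surely admissible. For such $h$, the function $g=h+W^x$ has increments in $\{-2,0,2\}$ and tends to $+\infty$ in both directions. We call $e\in\mathbb Z$ a *descent* of $g$ if $g(e+1)=g(e)-2$, and we call $g(e+1)$ its *level*.

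The function $W^x$ differs from its initial wedge only in an interval whose ends advance at rate at most $p_+$. To the left of this interval $g$ is nonincreasing, and to the right it is nondecreasing. Hence there is a variable $d_x$, depending only on the clocks, with $\mathbb Ed_x\le Ct$ and the following property: for every $h$, each of $h+W^x$ and $h+W^{x+1}$ has at most $d_x$ descents at any given level.

### 2.2 The soft minimum

Let $(G_e)_{e\in\mathbb Z}$ be independent of each other and of everything else, with $\mathbb P(G_e\ge n)=q^n$ for $n\ge0$ and $0^0=1$. Define

$$\Phi(g)=\min_{e\text{ descent of }g}\big(g(e+1)-2G_e\big),\qquad\Psi(g)=\mathbb E_G\Phi(g).$$

Let $\Phi'$ be the same minimum restricted to a set of descents whose levels are all at least $a$. For $g=h+W^x$ or $g=h+W^{x+1}$, a union bound over levels gives

$$\mathbb P_G(\Phi'\le a-r)+\mathbb E_G(a-r-\Phi')_+\le Cd_xe^{-cr},\qquad r>0.\tag{2.2}$$

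Since $g$ has a descent at level $\min g$, it follows that

$$\Phi(g)\le\min g,\qquad\mathbb P\big(\Phi(g)\le\min g-\mu\big)\le Ce^{-c\mu}.\tag{2.3}$$

Let $\mathsf m$ be an independent $q$-Poisson variable of parameter $q$, that is,

$$\mathbb P(\mathsf m=n)=q^n\frac{(q;q)_\infty}{(q;q)_n},\qquad\mathbb P(\mathsf m<n)=\prod_{i\ge0}(1-q^{n+i}),\qquad n\ge0 .$$

**Proposition 2.1.** For every admissible initial height $h_0=h$ and every $x$,

$$h_t(x)-2\mathsf m\ \overset{d}{=}\ \Phi(h+W^x).$$

*Proof.* Put $\phi(j)=1-q^j$ for $j\ge1$ and $\phi(j)=0$ for $j\le0$. Fix $s\equiv h(x)\pmod 2$. Work first on $[-N,N]$, with the heights at $\pm N$ frozen and $N$ so large that $h(-N)+|N+x|>s$.

For two height functions $h,\tilde h$, with $g=h+\tilde h$ of the parity of $s$ and $g(-N)>s$, set

$$F(h,\tilde h)=\prod_{e\text{ descent of }g}\phi\Big(\frac{g(e+1)-s}2\Big).$$

We claim that the generator has the same action on the two arguments of $F$. Consider the flips at one interior site.

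- If neither function has a local extremum there, there are no flips.
- If exactly one does, its flip exchanges a flat and a non-flat increment of $g$. The levels of the descents do not change, so both contributions vanish.
- If both have a minimum, or both have a maximum, the two flips have the same rate and produce the same $g$.
- If one has a minimum and the other a maximum, then $g$ is constant on the three sites, say equal to $s+2j$. The two contributions are $p_+(\phi(j)-1)F$ and $p_-(\phi(j-1)-1)F$. For $j\ge1$ they agree, because $p_+q^j=p_-q^{j-1}$. For $j\le0$ both vanish, because $g$ has a descent at level $s$ further to the left, so that $F=0$.

The claim follows. Generators acting on different arguments commute, so $\mathbb EF(h_t,\tilde h_0)=\mathbb EF(h_0,\tilde h_t)$.

Take $\tilde h_0=|\cdot-x|$ and let $N\to\infty$. The function $h_t+|\cdot-x|$ has exactly one descent at each of the levels $h_t(x),h_t(x)+2,\dots$, and no others. By finite speed of propagation and bounded convergence, the left side tends to

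$$\mathbb E\prod_{i\ge0}\phi\Big(\frac{h_t(x)-s}2+i\Big)=\mathbb P(h_t(x)-2\mathsf m>s).$$

The right side tends to $\mathbb P(\Phi(h+W^x)>s)$. ∎

Take expectations at $x$ and at $x+1$, and subtract. The shift cancels, and we obtain

$$\mathbb E[\sigma_t(x)\mid h_0=h]=\mathbb E\,D_x(h),\qquad D_x(h):=\Psi(h+W^{x+1})-\Psi(h+W^x).\tag{2.4}$$

### 2.3 Increments and near minimizers

Define

$$M_x(h)=\min_y\big(h(y)+W^x(y)\big),\qquad Z_x(h)=\{y:h(y)+W^x(y)\le M_x(h)+\mu\}.$$

Let $z_x^-(h)$ and $z_x^+(h)$ be the smallest and largest points of $Z_x(h)$. Both $D_x$ and $Z_x$ depend on $h$ only through its slopes.

**Lemma 2.2.** There is a variable $\mathcal E_x\ge0$, depending only on the clocks and with $\mathbb E\mathcal E_x\le Ce^{-c\mu}$, such that the following holds for all admissible $h$.

1. The points $z_x^\pm$ are nondecreasing in $x$.
2. $|D_x|\le1$ and $|M_{x+1}-M_x|\le1$.
3. If $Q_x\ge z_x^+$, then $M_{x+1}-M_x=1$ and $D_x\ge1-\mathcal E_x$. If $Q_x<z_x^-$, then $M_{x+1}-M_x=-1$ and $D_x\le-1+\mathcal E_x$.

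*Proof.* Write $g=h+W^x$, $g'=h+W^{x+1}$ and $Q=Q_x$. The statements about $M$ follow directly from (2.1).

(1) The difference $g'-g$ is nonincreasing. Let $y=z_x^+$ and let $y^*$ minimize $g'$. Either $y^*\ge y$, or
$$g'(y)-g'(y^*)\le g(y)-g(y^*)\le\mu.$$
In both cases $z_{x+1}^+\ge y$. The argument for $z^-$ is symmetric.

(2) The descents of $g'$ are those of $g$, possibly together with $Q$. Since $g'\le g+1$, we get $D_x\le1$.

For the other bound, compare $g$ with $g''=g'+1$, which equals $g+2$ on $y\le Q$ and $g$ on $y>Q$. If $Q$ is not a descent of $g''$, then $\Phi(g'')\ge\Phi(g)$. Otherwise $g(Q)=g(Q+1)=a$ for some $a$. Choose descents $e_0,e_1,\dots<Q$ of $g$ with levels $a,a+2,\dots$. In $g''$, the descents $Q,e_0,e_1,\dots$ have this same list of levels. Every other descent keeps its level or is raised. Hence $\Phi(g'')$ dominates $\Phi(g)$ in law, and $D_x\ge-1$.

(3) Let $\Phi_l$ and $\Phi_r$ be the soft minima of $g$ over descents $e<Q$ and $e>Q$. Let $\Phi_r'$ be that of $g'$ over descents $e\ge Q$. Using the same $G_e$ for both functions,

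$$\Phi(g)=\Phi_l\wedge\Phi_r,\qquad\Phi(g')=(\Phi_l+1)\wedge\Phi_r',\qquad\Phi_r'\le\Phi_r-1 .$$

If $Q\ge z_x^+$, then $\Phi_l\le M_x$, and all levels entering $\Phi_r'$ exceed $M_x+\mu-1$. In this case

$$\Phi(g')-\Phi(g)\ge1-(M_x+1-\Phi_r')_+ .$$

If $Q<z_x^-$, then $\Phi_r\le M_x$, and all levels entering $\Phi_l$ exceed $M_x+\mu$. In this case

$$\Phi(g')-\Phi(g)\le-1+(M_x-\Phi_l)_+ .$$

Now apply (2.2), and take $\mathcal E_x=Cd_xe^{-c\mu}$. ∎

## 3 Double sided initial conditions

We now locate the set $Z_x$ and count the second class particles that come near it.

### 3.1 Burke's property

We say that $h$ has *$(\alpha,\beta)$ data* if $h(0)=0$ and its slopes are independent, with mean $\tanh\alpha$ for $y<0$ and mean $\tanh\beta$ for $y\ge0$. Put

$$\ell_x(\gamma)=\frac t{2\cosh^2\gamma}+x\tanh\gamma,\qquad\text{so that}\qquad\ell_x'(\gamma)=\frac{x-t\tanh\gamma}{\cosh^2\gamma}.$$

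**Lemma 3.1.** For $(\alpha,\beta)$ data,

$$\mathbb E\,e^{(\alpha-\beta)h_t(x)}=\exp\int_\beta^\alpha\ell_x(\gamma)\,d\gamma .$$

*Proof.* Let $\nu$ be the initial law of the particles, with density $\rho_l$ on the left and $\rho_r$ on the right. Restrict the particles to $\{-N,\dots,N\}$. At the left end, inject at rate $p_+\rho_l$ and remove at rate $p_-(1-\rho_l)$. At the right end, remove at rate $p_+(1-\rho_r)$ and inject at rate $p_-\rho_r$.

Weight each trajectory by $e^{(\alpha-\beta)h_t(0)}$. A jump from $-1$ to $0$ then receives the factor

$$e^{2(\alpha-\beta)}=\frac{\rho_r(1-\rho_l)}{\rho_l(1-\rho_r)},$$

and the reverse jump receives its inverse. This factor is exactly the ratio of the $\nu$-weights after and before the jump.

Apply the weighted forward generator to $\nu$ and divide by $\nu(\eta)$. Each bond $(y,y+1)$, including $(-1,0)$, contributes $\eta(y+1)-\eta(y)$. The two ends contribute $\eta(-N)-\rho_l$ and $\rho_r-\eta(N)$. The sum is the constant $\rho_r-\rho_l$. Therefore, for every local function $F$,

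$$\mathbb E\big[e^{(\alpha-\beta)h_t(0)}F(\eta_t)\big]=e^{t(\rho_r-\rho_l)}\int F\,d\nu .$$

This passes to $N\to\infty$, by finite speed of propagation and because $|h_t(0)|$ is at most twice the number of rings at the origin.

Take $F=e^{(\alpha-\beta)(h_t(x)-h_t(0))}$, whose $\nu$-integral is $(\cosh\alpha/\cosh\beta)^x$. Since $\rho_r-\rho_l=(\tanh\alpha-\tanh\beta)/2$, the formula follows. ∎

Write $M_x(\alpha,\beta)$ for $M_x(h)$ when $h$ has $(\alpha,\beta)$ data.

**Lemma 3.2.** If $|\alpha-\beta|\le1/\mu$, then for $r\ge0$,

$$\mathbb P\Big((\alpha-\beta)M_x(\alpha,\beta)\ge\int_\beta^\alpha\ell_x(\gamma)\,d\gamma+r\Big)\le Ce^{-r}+Ce^{-c\mu}.$$

*Proof.* For large $t$ we have $\mathbb Ee^{2\mathsf m/\mu}\le2$. Proposition 2.1 and Lemma 3.1 then give

$$\mathbb Ee^{(\alpha-\beta)\Phi(h+W^x)}\le2\exp\int_\beta^\alpha\ell_x(\gamma)\,d\gamma .$$

By (2.3), we have $|\alpha-\beta|\,|M_x-\Phi|\le1$ outside an event of probability $Ce^{-c\mu}$. Apply Markov's inequality. ∎

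### 3.2 Location of the minimizer

**Lemma 3.3.** Let $h$ be stationary with mean slope $v$, and let $1\le K\le t^{1/20}$. Each of the following holds with probability at least $1-Ce^{-cK^3}$:

1. $Z_x(h)\subset[x-vt-Kw,\ x-vt+Kw]$, for a given $x$;
2. $|M_w(h)-M_0(h)-vw|\le CK^2t^{1/3}$.

*Proof.* Write $v=\tanh\alpha$, and couple all parameters monotonically in the slopes. Then

$$M_x(\alpha,\beta)=\mathsf L(\alpha)\wedge\mathsf R(\beta),$$

where $\mathsf L$ and $\mathsf R$ are the minima over $y\le0$ and $y\ge0$. The function $\mathsf L$ is nonincreasing and $\mathsf R$ is nondecreasing. Since $K^3\le\mu$, the error $Ce^{-c\mu}$ of Lemma 3.2 can be absorbed into $Ce^{-cK^3}$.

(1) By reflection it suffices to bound $z_x^+$. Translate so that $x-vt=-\delta$ with $\delta\in[Kw,Kw+1)$. We bound the probability that $z_x^+\ge0$. On this event $\mathsf R(\alpha)\le\mathsf L(\alpha)+\mu$. With $\lambda=\delta/(4t)$, it follows that

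$$M_x(\alpha,\alpha-\lambda)\ge\mathsf R(\alpha-\lambda)-\mu\ge M_x(\alpha-2\lambda,\alpha-\lambda)-\mu .$$

Apply Lemma 3.2 to both minima. Outside an event of probability $Ce^{-r}+Ce^{-c\mu}$, the last inequality implies

$$-\lambda\mu\le\int_{\alpha-\lambda}^\alpha\big(\ell_x(\gamma)-\ell_x(\gamma-\lambda)\big)\,d\gamma+2r.\tag{3.1}$$

On $[\alpha-2\lambda,\alpha]$ we have $x-t\tanh\gamma\le-\delta/2$. The integral is therefore at most $-c\lambda^2\delta\le-c_1K^3$. Take $r=c_1K^3/4$. Since $\lambda\mu\to0$ uniformly in $K$, inequality (3.1) is false for large $t$. This proves (1).

(2) Put $\lambda=Kt^{-1/3}$ and $r=K^3$. Translate so that the two points in question, $x_0$ and $x_0+w$, satisfy $x_0-vt\in[3\lambda t,3\lambda t+1)$. Let $x$ be either point. For $|\gamma-\alpha|\le\lambda$,

$$|\ell_x(\gamma)-\ell_x(\alpha)|\le C\lambda^2t=CK^2t^{1/3},$$

and also $r/\lambda=K^2t^{1/3}$.

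We have $\mathsf R(\alpha)\ge M_x(\alpha-\lambda,\alpha)$ and $\mathsf L(\alpha)\ge M_x(\alpha,\alpha+\lambda)$. Lemma 3.2 thus gives

$$M_x(\alpha,\alpha)\ge\ell_x(\alpha)-CK^2t^{1/3}$$

with the required probability.

For the upper bound, note that $x-t\tanh(\alpha+\lambda)\ge2\lambda t>Kw$. By (1), with the required probability,

$$\mathsf L(\alpha+\lambda)>\mathsf R(\alpha+\lambda)\ge\mathsf R(\alpha).$$

On this event $M_x(\alpha,\alpha)\le\mathsf R(\alpha)=M_x(\alpha+\lambda,\alpha)$. By Lemma 3.2, the last quantity is at most $\ell_x(\alpha)+CK^2t^{1/3}$ with the required probability.

Finally, $\ell_{x_0+w}(\alpha)-\ell_{x_0}(\alpha)=vw$. ∎

### 3.3 Counting second class particles

For $K\ge0$ define

$$\mathcal N_K=\#\{0\le x<w:\ |Q_x+ut|\le Kw\}.$$

**Lemma 3.4.** For $1\le K\le t^{1/20}$ we have $\|\mathcal N_K\|_2\le CK^2t^{1/3}$.

Moreover, let $\Lambda\ge0$ be any random variable with $\mathbb P(\Lambda>K)\le C_1e^{-c_1K^3}$ for $K$ in this range. Then, with constants depending also on $c_1,C_1$,

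$$\mathbb E[\mathcal N_\Lambda;\ \Lambda>K]\le Ct^{1/3}e^{-cK^3},\qquad0\le K\le t^{1/20}.\tag{3.2}$$

*Proof.* Let $h^\pm$ be stationary with mean slopes $u\pm4Kt^{-1/3}$. By Lemmas 3.3(1) and 2.2(1), with probability at least $1-Ce^{-cK^3}$,

$$z_x^+(h^+)<-ut-Kw,\qquad z_x^-(h^-)>-ut+Kw\qquad\text{for all }0\le x<w .$$

On this event, every such $x$ satisfies $Q_x\ge z_x^+(h^+)$ or $Q_x<z_x^-(h^-)$. Each $x$ counted by $\mathcal N_K$ satisfies both. By Lemma 2.2,

$$2\mathcal N_K\le\big(M_w(h^+)-M_0(h^+)\big)-\big(M_w(h^-)-M_0(h^-)\big).$$

Lemma 3.3(2) now gives

$$\mathbb P(\mathcal N_K>CK^2t^{1/3})\le Ce^{-cK^3}.$$

Since $\mathcal N_K$ is nondecreasing in $K$ and at most $w$, integrating this tail bound gives the $L^2$ estimate.

For (3.2), split according to $j<\Lambda\le j+1$, for integers $\lfloor K\rfloor\le j\le t^{1/20}-1$. By Cauchy–Schwarz, each term is at most $C(j+1)^2t^{1/3}e^{-cj^3}$. Larger values of $\Lambda$ contribute at most $Cw\,e^{-ct^{3/20}}$. ∎

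## 4 Relaxation of the density

Let $h$ be stationary with mean slope $u$. The object of this section is

$$U_t(x)=\mathbb E[\sigma_t(x)\mid h_0=h]-u=-2\big(\mathbb E[\eta_t(x)\mid\eta_0]-\rho\big).$$

### 4.1 Tail bounds

*Proof of (1.2).* Let $h'$ be stationary with mean slope $u'=u+Kt^{-1/3}$, independent of $h$. By (2.4) and stationarity, $\mathbb ED_0(h')=u'$. Hence

$$U_t(0)-Kt^{-1/3}=\mathbb E\big[D_0(h)-D_0(h')\mid h\big].$$

By Lemma 2.2, the difference $D_x(h)-D_x(h')$ is at most $2$. It is at most $\mathcal E_x$ unless

$$z_x^-(h)\le Q_x<z_x^+(h').\tag{4.1}$$

The probability of (4.1) does not depend on $x$, by translation invariance. Jensen's inequality therefore gives

$$\mathbb E\big(U_t(0)-Kt^{-1/3}\big)_+\le\frac2w\,\mathbb E\#\{0\le x<w:\text{(4.1) holds}\}+Ce^{-c\mu}.$$

Let $\Lambda\ge0$ be the smallest number such that

$$z_0^-(h)\ge-ut-\Lambda w,\qquad z_w^+(h')\le w-u't+\Lambda w .$$

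By Lemma 3.3(1), it satisfies the hypothesis of Lemma 3.4. By Lemma 2.2(1), condition (4.1) with $0\le x<w$ implies

$$-\Lambda w\le Q_x+ut<(\Lambda+1-K)w .$$

This forces $\Lambda>(K-1)/2$ and $|Q_x+ut|\le\Lambda w$. From (3.2) we obtain

$$\mathbb E\big(U_t(0)-Kt^{-1/3}\big)_+\le Ct^{-1/3}e^{-cK^3}.$$

Markov's inequality gives $\mathbb P(U_t(0)>(K+1)t^{-1/3})\le Ce^{-cK^3}$. Reflection gives the other tail. Adjusting the constants proves (1.2). ∎

Since $|U_t|\le2$, integrating (1.2) shows that for every $p\ge2$,

$$\sup_{t>0}\,t^{1/3}\|U_t(0)\|_p<\infty,\qquad\limsup_{t\to\infty}\,t^{1/3}\|U_t(0)\|_p\le Cp^{1/3},\tag{4.2}$$

with $C$ independent of $p$. In particular, the upper bound in (1.3) holds.

### 4.2 Equicontinuity

**Proposition 4.1.** We have

$$\lim_{\delta\downarrow0}\ \limsup_{t\to\infty}\ \max_{|j|\le\delta w}\ t^{1/3}\|U_t(j)-U_t(0)\|_2=0 .$$

The proof rests on the fact that the minima on the two sides of a given point are rarely close. Fix $K\ge1$ and set $I=\{y\in\mathbb Z:|y+ut|\le(K+1)w\}$. For an integer $z$ with $|z+ut|\le Kw$, define

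$$\Gamma_{x,z}=\min_{y\in I,\ y>z}(h+W^x)(y)-\min_{y\in I,\ y\le z}(h+W^x)(y).$$

Also define

$$\pi_{t,\varepsilon}=\max_{0\le x<w}\ \max_{|z+ut|\le Kw}\mathbb P\big(|\Gamma_{x,z}|\le3\varepsilon t^{1/3}\mid\text{clocks}\big).$$

**Lemma 4.2.** We have $\lim_{\varepsilon\downarrow0}\limsup_{t\to\infty}\|\pi_{t,\varepsilon}\|_2=0$.

*Proof.* It suffices to show that $\pi_{t_n,\varepsilon_n}\to0$ in probability whenever $t_n\to\infty$ and $\varepsilon_n\to0$. With linear interpolation between sites, set

$$\widehat W_t(\hat x,\hat y)=t^{-1/3}\Big(W^{\hat xw}(-ut+\hat yw)-\tfrac12(1+u^2)t+u(\hat y-\hat x)w\Big),$$

$$\hat h_t(\hat y)=t^{-1/3}\big(h(-ut+\hat yw)-h(-ut)-u\hat yw\big).$$

In these coordinates, $t^{-1/3}(h+W^x)$ equals $\hat h_t+\widehat W_t(\hat x,\cdot)$ up to a term independent of $\hat y$. By Donsker's theorem, $\hat h_t$ converges to a nondegenerate Brownian motion $B$. By (A2) and Skorokhod's representation, we may assume that $\widehat W_{t_n}\to\widehat W$ locally uniformly, almost surely.

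By (2.1), the function $\widehat W(\hat x,\cdot)-\widehat W(0,\cdot)$ is nonincreasing for $\hat x\ge0$. Combining this with (A2) and (A3), we find that almost surely, simultaneously for all $\hat x\in[0,1]$ and $\hat z\in[-K,K]$,

$$\liminf_{r\downarrow0}\frac{\widehat W(\hat x,\hat z+r)-\widehat W(\hat x,\hat z)}{\sqrt r}<\infty .\tag{4.3}$$

Fix such a realization. Suppose that $\pi_{t_n,\varepsilon_n}\ge\kappa>0$ along a subsequence. Pass to a further subsequence along which the maximizing pairs, rescaled, converge to some $(\hat x,\hat z)$. The difference of the two minima is continuous in the function and in the cut point. By the portmanteau theorem, the minima of $B+\widehat W(\hat x,\cdot)$ over $[-K-1,\hat z]$ and over $[\hat z,K+1]$ coincide with probability at least $\kappa$. This contradicts (4.3) and Lemma B.1. ∎

*Proof of Proposition 4.1.* By (4.2) with $p=4$ and interpolation, it suffices to prove the statement in $L^1$. Let $h'=h(\cdot+j)$, which is again stationary. Translation covariance and (2.4) give

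$$\|U_t(j)-U_t(0)\|_1\le\mathbb E|D_0(h)-D_0(h')|.$$

Call $x$ *regular* if $Q_x\ge z_x^+$ for both $h$ and $h'$, or if $Q_x<z_x^-$ for both. For regular $x$, Lemma 2.2 gives $|D_x(h)-D_x(h')|\le\mathcal E_x$. The joint law of the slopes of $h$ and $h'$ and of the clocks is translation invariant. Hence

$$\|U_t(j)-U_t(0)\|_1\le\frac2w\,\mathbb E\#\{0\le x<w:x\text{ is not regular}\}+Ce^{-c\mu}.\tag{4.4}$$

Let $\Lambda$ be the smallest number such that $Z_x(h)$ and $Z_x(h')$ lie in $[-ut-\Lambda w,-ut+\Lambda w]$ for all $0\le x\le w$. By Lemmas 2.2(1) and 3.3(1), it satisfies the hypothesis of Lemma 3.4, uniformly in $j$. Every non-regular $x$ in (4.4) is counted by $\mathcal N_\Lambda$.

Fix $K$ and $\varepsilon$, and let

$$E=\Big\{\max_{y\in I}|h(y+j)-h(y)-uj|\le\varepsilon t^{1/3}\Big\}.$$

Suppose that $\Lambda\le K$, that $E$ occurs, and that $x$ is counted by $\mathcal N_K$. If $|\Gamma_{x,Q_x}|>2\varepsilon t^{1/3}+\mu$, then the same side of $Q_x$ has the smaller minimum for both $h$ and $h'$, by a margin exceeding $\mu$. In that case $x$ is regular. For large $t$, a non-regular $x$ must therefore satisfy $|\Gamma_{x,Q_x}|\le3\varepsilon t^{1/3}$.

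The positions $Q_x$ depend only on the clocks. The expected count in (4.4) is thus at most

$$\mathbb E[\mathcal N_\Lambda;\Lambda>K]+\|\mathcal N_K\|_2\,\mathbb P(E^c)^{1/2}+\mathbb E[\mathcal N_K\pi_{t,\varepsilon}].$$

By Lemma 3.4, this is at most

$$Ct^{1/3}\Big(e^{-cK^3}+K^2\,\mathbb P(E^c)^{1/2}+K^2\|\pi_{t,\varepsilon}\|_2\Big).$$

By Donsker's theorem, $\mathbb P(E^c)\to0$ uniformly in $|j|\le\delta w$ as $t\to\infty$ and then $\delta\downarrow0$. After these limits, let $\varepsilon\downarrow0$, using Lemma 4.2, and finally let $K\to\infty$. ∎

## 5 Asymptotics along the characteristic line

We combine the estimates of Section 4 with the known weak limits.

### 5.1 The two-point function

The time reversal of the stationary ASEP is the ASEP with $p_+$ and $p_-$ exchanged, which is its mirror image. Condition on the configuration at time $t/2$. The Markov property gives

$$4S(x,t)=\mathbb E\big[U_{t/2}(x)\,U^*\big],\tag{5.1}$$

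where $U^*=\mathbb E[\sigma_0(0)\mid\eta_{t/2}]-u$ has the law of $U_{t/2}(0)$. In particular, (4.2) yields

$$0\le S(x,t)\le Ct^{-2/3}\qquad\text{for all }x\in\mathbb Z,\ t>0.\tag{5.2}$$

*Proof of Theorem 1.2.* The function

$$f_t(y)=\frac{b_t}\chi\,S(\lfloor ut+b_ty\rfloor,t)$$

is a probability density. By (5.1), Cauchy–Schwarz, (4.2) and Proposition 4.1,

$$\lim_{\delta\downarrow0}\ \limsup_{t\to\infty}\ \sup_{|y-y'|\le\delta}|f_t(y)-f_t(y')|=0.\tag{5.3}$$

Let $\kappa_\delta$ be a smooth probability density supported in $[-\delta,\delta]$. The weak convergence (A1) implies that $f_t*\kappa_\delta\to f_{\rm KPZ}*\kappa_\delta$ uniformly on $\mathbb R$. By (5.3), the quantity $\limsup_t\|f_t-f_t*\kappa_\delta\|_\infty$ tends to $0$ with $\delta$. It follows that $f_{\rm KPZ}*\kappa_\delta$ converges uniformly as $\delta\downarrow0$. Its limit is the bounded, uniformly continuous version of $f_{\rm KPZ}$, and $f_t$ converges uniformly to this version. ∎

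*Proof of the lower bound in (1.3).* Theorem 1.2 gives $\max_xS(x,2t)\ge ct^{-2/3}$ for large $t$. By (5.1), we have $4S(x,2t)\le\|U_t(0)\|_2^2$. ∎

### 5.2 The occupation time

*Proof of Theorem 1.3.* Now $u=0$, $\chi=1/4$ and $b_t=2^{1/3}t^{2/3}$.

**The variance.** By Theorem 1.2,

$$s^{2/3}S(0,s)\to2^{-7/3}f_{\rm KPZ}(0).$$

Insert this in (1.1), using (5.2) and $\int_0^1(1-s)s^{-2/3}ds=9/4$. We get

$$t^{-4/3}\operatorname{Var}A_t\to9\cdot2^{-10/3}f_{\rm KPZ}(0).$$

To see that the limit is positive, choose $y$ with $f_{\rm KPZ}(y)>0$. Consider the covariance of the occupation times of the sites $0$ and $\lfloor yb_t\rfloor$. It is at least $ct^{4/3}$ for large $t$, by Theorem 1.2 and the nonnegativity of $S$. It is at most $\operatorname{Var}A_t$, by Cauchy–Schwarz. This proves (1).

**Replacement by a spatial average.** Put $A^T(t)=T^{-2/3}A_{Tt}$. With $n=\lfloor\delta b_T\rfloor$, set

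$$A^{T,\delta}(t)=T^{-2/3}\int_0^{Tt}\frac1n\sum_{x=0}^{n-1}\big(\eta_s(x)-\tfrac12\big)\,ds .$$

The coefficients of $\eta(0)-n^{-1}\sum_{x=0}^{n-1}\eta(x)$ sum to zero, and their absolute values sum to at most $2$. Hence

$$\mathbb E\big(A^T(t)-A^{T,\delta}(t)\big)^2\le8T^{2/3}\int_0^t(t-s)\max_{|x|<n}|S(x,Ts)-S(0,Ts)|\,ds .$$

Let $\omega$ be the modulus of continuity of $f_{\rm KPZ}$, which is bounded. By (5.2), Theorem 1.2 and dominated convergence,

$$\limsup_{T\to\infty}\mathbb E\big(A^T(t)-A^{T,\delta}(t)\big)^2\le C\int_0^t(t-s)s^{-2/3}\omega(\delta s^{-2/3})\,ds\ \xrightarrow[\delta\downarrow0]{}\ 0.\tag{5.4}$$

**Convergence.** Let $\mathfrak h^T$ be as in (A4), and put $X^T(s)=\mathfrak h^T(s,\delta)-\mathfrak h^T(s,0)$. Then

$$A^{T,\delta}(t)=(1+o(1))\,2^{-5/3}\delta^{-1}\int_0^tX^T(s)\,ds ,$$

where the prefactor is deterministic. Each $X^T(s)$ is a normalized sum of independent centered Bernoulli variables. Its fourth moment is therefore bounded uniformly in $T$ and $s$.

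Approximate the time integral by sampling $J$ independent uniform times. The $L^2$ error is $O(J^{-1/2})$, uniformly in $T$, and the same holds for $\mathfrak h$. Thus (A4) gives

$$A^{T,\delta}(t)\Rightarrow2^{-5/3}\mathcal A_\delta(t),\qquad\mathcal A_\delta(t)=\frac1\delta\int_0^t\big(\mathfrak h(s,\delta)-\mathfrak h(s,0)\big)\,ds ,$$

jointly for finitely many $t$ and $\delta$. The bound on fourth moments gives convergence of the first two moments as well.

By (5.4), $\mathcal A_\delta(t)$ is Cauchy in $L^2$ as $\delta\downarrow0$. The same estimate shows that the finite-dimensional laws of $A^T$, and their first two moments, converge to those of $2^{-5/3}\mathcal A$.

Finally, (1.1) and (5.2) give $\mathbb E(A^T(t)-A^T(s))^2\le C|t-s|^{4/3}$. Kolmogorov's criterion yields tightness in $C[0,\infty)$ and a continuous version of $\mathcal A$. This proves (2), together with the first sentence of (3).

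**The limit is not Gaussian.** Let $Y^T$ be the conditional expectation of $A^T(2)-A^T(1)$ given the process up to time $T$. It has the law of

$$-\tfrac12T^{-2/3}\int_0^TU_s(0)\,ds .$$

By Minkowski's inequality and (4.2), $\limsup_T\|Y^T\|_p\le Cp^{1/3}$ for every $p\ge2$. For bounded continuous $\varphi$ and $1/p+1/p'=1$,

$$\big|\mathbb E\big[\varphi(A^T(1))\,(A^T(2)-A^T(1))\big]\big|\le\|Y^T\|_p\,\|\varphi(A^T(1))\|_{p'} .$$

We may pass to the limit, since the variables $A^T(t)$ are bounded in $L^2$. Taking the supremum over $\varphi$ then gives

$$\big\|\mathbb E[\mathcal A(2)-\mathcal A(1)\mid\mathcal A(1)]\big\|_p\le Cp^{1/3}.$$

Suppose that $(\mathcal A(1),\mathcal A(2))$ were Gaussian. By the covariance found above, this conditional expectation would equal $(2^{1/3}-1)\mathcal A(1)$. Its $L^p$ norm would then be at least $c\sqrt p$, which is a contradiction for large $p$. ∎

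## 6 Finite range exclusion processes

The order of the variance passes to other jump laws through a comparison of resolvents.

*Proof of Corollary 1.4.* Let $\tilde S$ be the two-point function of the given process. It is nonnegative, by the basic coupling. Put

$$R(\lambda)=\int_0^\infty e^{-\lambda s}\tilde S(0,s)\,ds,\qquad H(t)=\int_0^t\tilde S(0,s)\,ds .$$

For the totally asymmetric nearest neighbor process, the corresponding Laplace transform has order $\lambda^{-1/3}$ as $\lambda\downarrow0$, by Theorems 1.2 and 1.3(1). Applying (A5) to $F=\eta(0)-1/2$ gives

$$c\lambda^{-1/3}\le R(\lambda)\le C\lambda^{-1/3}$$

for small $\lambda$. Since $H(t)\le eR(1/t)$, we obtain $H(t)\le Ct^{1/3}$ for large $t$.

Conversely, for $N\ge1$ and small $\lambda$,

$$R(\lambda)=\lambda\int_0^\infty e^{-\lambda s}H(s)\,ds\le H(N/\lambda)+C\lambda^{-1/3}\int_N^\infty e^{-r}r^{1/3}\,dr .$$

Choosing $N$ large gives $H(t)\ge ct^{1/3}$ for large $t$. The result follows from $\operatorname{Var}A_t=2\int_0^tH(s)\,ds$. ∎

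## Appendix A. Results from the literature

**(A1)** ([1, 20]; for $q=0$, [5, 16].) The probability measures

$$\chi^{-1}\sum_xS(x,t)\,\delta_{(x-ut)/b_t}$$

converge weakly to $f_{\rm KPZ}(y)\,dy$. Here $f_{\rm KPZ}$ is one quarter of the second derivative of the variance of the Baik–Rains law with respect to its parameter, in the normalization of [23].

**(A2)** ([2].) For $q\in[0,1)$ and $u\in(-1,1)$, the field $\widehat W_t$ of Lemma 4.2 converges in law, uniformly on compact sets, to the Airy sheet, up to a sign and deterministic rescalings. In particular, $\widehat W(0,\cdot)$ is a rescaled parabolic Airy$_2$ process up to sign. On each compact interval, its increments have a law that is absolutely continuous with respect to that of a Brownian motion [12].

**(A3)** ([14].) For a standard Brownian motion $B$, almost surely

$$\sup_z\ \liminf_{r\downarrow0}\frac{B(z+r)-B(z)}{\sqrt r}=1 .$$

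**(A4)** ([3, 24]; for $q=0$, [22].) At density $1/2$, with $h_0(0)=0$, the space-time finite-dimensional laws of

$$\mathfrak h^T(s,y)=-2^{1/3}T^{-1/3}\big(h_{Ts}(\lfloor yb_T\rfloor)-Ts/2\big)$$

converge to those of $\mathfrak h$.

**(A5)** ([29].) Let $\mathcal L$ be the generator of a process as in Corollary 1.4. Let $\mathcal L_1$ be that of the totally asymmetric nearest neighbor process with drift in the same direction. There are $C,\beta_1,\beta_2>0$ such that, for all local $F$ and all $\lambda>0$,

$$C^{-1}\langle F,(\beta_1\lambda-\mathcal L_1)^{-1}F\rangle\le\langle F,(\lambda-\mathcal L)^{-1}F\rangle\le C\langle F,(\beta_2\lambda-\mathcal L_1)^{-1}F\rangle .$$

The inner product is taken under the Bernoulli measure.

## Appendix B. Absence of ties

**Lemma B.1.** Let $a$ be a continuous function on $[-K-1,K+1]$, let $|z|\le K$, and suppose that

$$\liminf_{r\downarrow0}\frac{a(z+r)-a(z)}{\sqrt r}<\infty .$$

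If $B$ is a nondegenerate Brownian motion, then the minima of $a+B$ over $[-K-1,z]$ and over $[z,K+1]$ are almost surely different.

*Proof.* Choose $C$ and $r_n\downarrow0$ with $a(z+r_n)-a(z)\le C\sqrt{r_n}$. The events $\{B(z+r_n)-B(z)<-C\sqrt{r_n}\}$ all have the same positive probability. Infinitely many of them therefore occur with positive probability, and by Blumenthal's law they do so almost surely.

The minimum over $[z,K+1]$ is thus almost surely not attained at $z$. It equals the minimum over $[z+\delta,K+1]$ for some rational $\delta>0$. For fixed $\delta$, the difference between that minimum and the minimum over $[-K-1,z]$ is $B(z+\delta)-B(z)$ plus an independent variable. Its law therefore has no atom. ∎
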